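\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introtheorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincorollary}{Main Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\partial}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{The Tits Alternative in Proper Two-Dimensional CAT(0) Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a proper $\CAT(0)$ space of dimension at most two, and let $\Gamma$ be any group of isometries of $X$.
We show that $\Gamma$ fixes a point at infinity, preserves a flat, or contains a free group of rank two with undistorted orbits.
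The action need not be discrete or cocompact, and $X$ need not be a complex, be geodesically complete, or have bounded geometry.
The main step is to prove that a counterexample would satisfy the duality condition on a geodesically complete convex subset of intrinsic rank two.
As a consequence, every torsion-free discrete group of isometries of $X$ is metabelian or contains a nonabelian free group.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a proper $\CAT(0)$ space with visual boundary $\bd X$.
A \emph{flat} in $X$ is a subset isometric to $\R^k$ for some $k \ge 0$.
We call a group of isometries of $X$ \emph{elementary} if it fixes a point of $\bd X$ or preserves a flat.
The basic criterion for being elementary is the following.

\begin{introtheorem}[Adams and Ballmann \cite{ab}]
Every amenable group of isometries of a proper $\CAT(0)$ space is elementary.
\end{introtheorem}

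In its geometric form, the Tits alternative asks whether amenability can be weakened here to the absence of nonabelian free subgroups.
This is a well-known open problem even for subgroups of groups acting geometrically, and it is closely tied to rank rigidity.
Ballmann and Eberlein \cite{be} used rank rigidity to find a free subgroup in the fundamental group of every nonflat closed manifold of nonpositive curvature.
For singular spaces, Ontaneda and Ricks \cite{or} showed that the duality condition leads to a well-defined rank, and Cavallucci, Lytchak and Stadler \cite{cls,cls2} have recently proved rank rigidity for geometric actions.
These results concern large groups.
A general group of isometries is not cocompact, need not satisfy the duality condition, and may live on a convex subset that is not geodesically complete.

We show that in dimension two, a nonelementary group without free subgroups would be forced to recover geodesic completeness and the duality condition.
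This leads to our main result.
Call a free group of rank two in $\Isom(X)$ \emph{undistorted} if its orbit maps are quasi-isometric embeddings.

\begin{maintheorem}
Let $X$ be a proper $\CAT(0)$ space of topological dimension at most two, and let $\Gamma$ be any subgroup of $\Isom(X)$.
Then $\Gamma$ fixes a point of $\bd X$, preserves a flat, or contains an undistorted free group of rank two.
\end{maintheorem}

For torsion-free discrete groups we also treat the elementary case (Section~\ref{sec:application}), and obtain a purely algebraic alternative.

\begin{maincorollary}
Let $N$ be a complete, locally compact length space of nonpositive curvature and dimension at most two.
Every subgroup of $\pi_1(N)$ is metabelian or contains a nonabelian free group.
\end{maincorollary}

Earlier results in dimension two rely on a cell structure or on cocompactness.
Ballmann and Brin \cite{bb} proved rank rigidity, and deduced the existence of free subgroups, for geometric actions on geodesically complete $2$-complexes.
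Osajda and Przytycki \cite{op} proved the Tits alternative for actions with uniformly finite cell stabilizers on $\CAT(0)$ triangle complexes with finitely many shapes.
(Their complexes need not be locally finite, so neither result contains the other.)
Stadler \cite{stadler} proved rank rigidity, with a form of the Tits alternative, for geometric actions on spaces without $3$-flats.
In higher dimensions the alternative is known for cube complexes \cite{sw,cs}, and torsion subgroups of $\CAT(0)$ groups are now known to be finite \cite{hijkw}.
The Main Theorem assumes nothing about the action, and nothing about the space beyond local compactness and dimension.

Here is an outline of the proof.
As in \cite{hijkw}, we start with a random walk and the theorems of Izeki \cite{izeki} and Karlsson--Margulis \cite{km}.
They give a closed invariant set $\Lambda \subseteq \bd X$ in which almost all pairs of points are antipodal.
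If no ping-pong game can be played on $\Lambda$, then any two of its points are joined inside $\Lambda$ by a Tits path of length at most $\pi$.
It follows that, seen from any point of $X$, the set $\Lambda$ is a tree or contains a circle.
We show that the points of the second kind are dense in a geodesically complete convex set $Z$ with $\bd Z = \Lambda$.
By \cite{or}, every geodesic of $Z$ lies in a flat plane.
In such a space every flat plane has visual diameter at least $\pi/24$ from every point, whereas the random walk produces planes that look arbitrarily small.
The idea of getting a contradiction by collapsing the boundary of a flat also appears in \cite{cls2}, where it is combined with cocompactness.

We do not settle the problem in higher dimensions.
The ping-pong criterion (Theorem~\ref{intermediate}) holds in every proper $\CAT(0)$ space, but the construction of $Z$ uses in an essential way that spaces of directions are at most one-dimensional.

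\section{Preliminaries}

Let $X$ be a proper $\CAT(0)$ space with base point $o$; our general reference is \cite{bh}.
Topological terms on $\bd X$ refer to the cone topology, which is compact and metrizable.
For $\xi \in \bd X$, write $[x,\xi)$ for the ray from $x$ to $\xi$, write $\xi(r)$ for the point of $[o,\xi)$ at distance $r$ from $o$, and write $b_\xi$ for the Busemann function with $b_\xi(o) = 0$.

The Tits angle $\angle$ is a lower semicontinuous metric on $\bd X$ with values in $[0,\pi]$, and $(\bd X,\angle)$ is a complete $\CAT(1)$ space.
Lengths of paths in $\bd X$ are measured with $\angle$.
Two points of a $\CAT(1)$ space are \emph{antipodal} if their distance is $\pi$.
We write $(\Sigma_x,\angle_x)$ for the space of directions at $x$.
The natural map $\log_x \colon \bd X \to \Sigma_x$ is continuous, and is $1$-Lipschitz with respect to $\angle$.
Along a ray $[x,\eta)$, the convex function $b_\xi$ has
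\begin{equation}\label{slopes}
\text{initial slope } -\cos\angle_x(\xi,\eta) \quad \text{and asymptotic slope } -\cos\angle(\xi,\eta).
\end{equation}
The formula for the initial slope also holds along segments.

Points $\xi,\eta \in \bd X$ are \emph{$\Gamma$-dual} if $g_n o \to \xi$ and $g_n^{-1} o \to \eta$ for some sequence $g_n \in \Gamma$.
Dual pairs form a closed set.
The \emph{duality condition} says that the two endpoints of every geodesic line are dual.
We will use the following result.

\begin{theorem}[Main Theorem of \cite{or}]\label{intrinsic rank}
Let $Z$ be a proper, geodesically complete $\CAT(0)$ space on which some group of isometries satisfies the duality condition.
There is an integer $k$ such that the geodesics whose parallel set is isometric to $\R^k$ are dense in the space of all geodesics of $Z$.
\end{theorem}

The first part of the next lemma is the $\pi$-convergence of Papasoglu and Swenson \cite{ps}.
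We include a proof because our groups need not be discrete.

\begin{lemma}\label{convergence}
Let $g_n \in \Isom(X)$ with $g_n o \to \xi \in \bd X$ and $g_n^{-1} o \to \eta \in \bd X$, and let $\zeta_n \to \zeta$ in $\bd X$.
\begin{enumerate}
\item Every accumulation point $\zeta'$ of $(g_n\zeta_n)$ satisfies $\angle(\zeta',\xi) \le \pi - \angle(\zeta,\eta)$.
\item If $\angle(\zeta,\eta) > \pi/2$, then $b_{\zeta_n}(g_n^{-1}o) \to +\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_n \colon [0,T_n] \to \R$ be the restriction of $b_{\zeta_n}$ to the segment from $o$ to $g_n^{-1}o$.
It is convex, $f_n(0) = 0$, and $f_n(r) \to b_\zeta(\eta(r))$ for each $r$.
In the situation of (ii) this limit is positive for large $r$, so $f_n(T_n) \to +\infty$.

For (i), assume $g_n \zeta_n \to \zeta'$.
Applying $g_n$, we see that $f_n(T_n - r) - f_n(T_n) \to b_{\zeta'}(\xi(r))$.
Convexity gives $f_n(r) \le f_n(T_n) - f_n(T_n - r)$, hence $b_\zeta(\eta(r)) + b_{\zeta'}(\xi(r)) \le 0$.
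By \eqref{slopes} we obtain $\cos\angle(\zeta,\eta) + \cos\angle(\zeta',\xi) \ge 0$.
\end{proof}

By Kleiner \cite[Theorem A]{kleiner}, the geometric dimension of a space with an upper curvature bound is the supremum of the topological dimensions of its compact subsets.
If $\dim X \le 2$, then every $\Sigma_x$ has dimension at most one, and so does $(\bd X,\angle)$ \cite[Proposition 2.1]{cl}.
The next lemma lists the properties of such spaces that we need.
Part (iv) is a special case of an observation of Balser and Lytchak \cite{bl}.
By a \emph{circle} we mean a topologically embedded circle.

\begin{lemma}\label{one-dimensional}
Let $\Sigma$ be a $\CAT(1)$ space of dimension at most one, with distances at most $\pi$.
\begin{enumerate}
\item No open ball of radius $\pi$ contains a circle.
\item Every geodesic triangle of perimeter less than $2\pi$ is a tripod.
\item If $d(p,q) < \pi$, every path of length at most $\pi$ from $p$ to $q$ contains $[p,q]$.
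\item Every circle contains an antipode of every point of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A circle in an open ball of radius $\pi$ can be contracted along geodesics inside a compact set.
But a circle is a retract of every one-dimensional compact metric space containing it.
This proves (i), and (iv) is a restatement of (i).
A closed curve of length less than $2\pi$ lies in an open ball of radius $\pi$, so its image contains no circle.
This gives (ii) and (iii).
\end{proof}

\section{Duality and Random Walks}

In this section and the next, $X$ is a proper $\CAT(0)$ space of any dimension and $\Gamma \le \Isom(X)$ is countable and nonelementary.
Fix a symmetric probability measure $\mu$ on $\Gamma$ that charges every element and satisfies $\sum_g \mu(g)\, d(o,go)^2 < \infty$.
Let $w_n = s_1 \cdots s_n$, where the $s_i$ are independent with law $\mu$.
The \emph{drift} is the almost sure limit $\lambda = \lim d(o,w_n o)/n$.

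We need two theorems about this walk.
Izeki \cite[Theorem A]{izeki} proved that, for such a measure on a countable group acting on a proper $\CAT(0)$ space, vanishing drift implies that the group is elementary.
So here $\lambda > 0$.
By Karlsson and Margulis \cite[Theorem 2.1]{km}, there is then almost surely a point $\xi \in \bd X$ with $d(w_n o, \xi(\lambda n))/n \to 0$.
In particular $w_n o \to \xi$.

Let $\nu$ be the law of $\xi$, and let $\Lambda \subseteq \bd X$ be the support of $\nu$.
We have $\nu = \sum_g \mu(g)\, g_*\nu$, so $\Lambda$ is $\Gamma$-invariant.
The following facts are standard in spirit; compare \cite{kaimanovich} for (ii).

\begin{lemma}\label{walk}
The measure $\nu$ and its support have the following properties.
\begin{enumerate}
\item Almost every pair in $(\Lambda \times \Lambda, \nu \times \nu)$ is antipodal.
\item The diagonal action of $\Gamma$ on $(\Lambda \times \Lambda,\nu \times \nu)$ is ergodic.
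\item Any two points of $\Lambda$ are $\Gamma$-dual.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(w_n)$ and $(w_n')$ be independent walks with limits $\xi$ and $\xi'$.
Since $\mu$ is symmetric, $d(w_n o, w_n' o)$ has the same law as $d(o,w_{2n}o)$.
Hence $d(\xi(\lambda n),\xi'(\lambda n))/n \to 2\lambda$, which means that $\angle(\xi,\xi') = \pi$.

For (ii), take independent $s_i$ for all $i \in \mathbb{Z}$.
The pair formed by the limits of $s_1 \cdots s_n o$ and $s_0^{-1} s_{-1}^{-1} \cdots s_{-n}^{-1} o$ has law $\nu \times \nu$.
Shifting the sequence moves this pair by $s_1^{-1}$.
So an invariant Borel set of pairs defines a shift-invariant event, which has probability $0$ or $1$.

For (iii), put $g_n = w_n (w_n')^{-1}$.
Both $(w_n,g_n)$ and $(w_n',g_n^{-1})$ have the law of $(w_n,w_{2n})$.
Therefore $g_n o \to \xi$ and $g_n^{-1} o \to \xi'$ in probability, and almost surely along a subsequence.
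The closed set of dual pairs thus has full measure, so it contains $\Lambda \times \Lambda$.
\end{proof}

We will twice use the function
\[
\Phi(\zeta) = -\int \cos\angle(\zeta,\xi)\, d\nu(\xi), \qquad \zeta \in \bd X.
\]
It is lower semicontinuous by Fatou's lemma, and $\Phi(\zeta) = \sum_g \mu(g)\, \Phi(g^{-1}\zeta)$.

\section{Intermediate Points}

The next theorem is the only place where free subgroups enter the proof of the Main Theorem.

\begin{theorem}\label{intermediate}
Assume $\Gamma$ contains no undistorted free group of rank two.
Then for all $\xi,\eta \in \Lambda$ and $t \in (0,\pi)$ there is $\zeta \in \Lambda$ with
\[
\angle(\xi,\zeta) \le t \quad \text{and} \quad \angle(\zeta,\eta) \le \pi - t.
\]
\end{theorem}

\begin{proof}
By symmetry we may assume $t \le \pi/2$.
Let $W$ be the set of pairs $(\xi,\eta) \in \Lambda \times \Lambda$ for which no such $\zeta$ exists.
It is $\Gamma$-invariant, and it is open because $\Lambda$ is compact and $\angle$ is lower semicontinuous.
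Suppose $W$ is not empty.
Then it has full measure by Lemma~\ref{walk}(ii).
So there are four points $\xi_i \in \Lambda$, indexed by $i \in \{\pm 1,\pm 2\}$, with $(\xi_j,\xi_i) \in W$ whenever $i \ne j$.
The compact sets
\[
A_i = \{\zeta \in \Lambda : \angle(\zeta,\xi_i) \le t\}, \qquad
B_i = \{\zeta \in \Lambda : \angle(\zeta,\xi_i) \le \pi - t\}
\]
satisfy $A_j \cap B_i = \varnothing$ for $i \ne j$.
Choose a compact neighborhood $U_j$ of $A_j$ in $\Lambda$ that misses $B_i$ for all $i \ne j$.

By Lemma~\ref{walk}(iii), there are $g_{i,n} \in \Gamma$ with $g_{-i,n} = g_{i,n}^{-1}$ and $g_{i,n} o \to \xi_i$.
If $j \ne -i$, every point of $U_j$ makes an angle greater than $\pi - t \ge \pi/2$ with $\xi_{-i}$.
By Lemma~\ref{convergence} and compactness, for large $n$ the elements $g_i = g_{i,n}$ satisfy
\[
g_i \zeta \in U_i \quad \text{and} \quad b_\zeta(g_i^{-1}o) \ge 1
\qquad \text{for all } \zeta \in U_j \text{ with } j \ne -i.
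\]

Let $w = g_{i_m} \cdots g_{i_1}$ be a reduced word.
Put $\zeta_0 = \xi_{i_1}$ and $\zeta_k = g_{i_k}\zeta_{k-1}$.
Inductively $\zeta_k \in U_{i_k}$, and the cocycle identity for Busemann functions gives
\[
d(o,wo) \ge b_{\zeta_0}(w^{-1}o) = \sum_{k=1}^m b_{\zeta_{k-1}}(g_{i_k}^{-1}o) \ge m.
\]
So $g_1$ and $g_2$ generate an undistorted free group, a contradiction.
\end{proof}

The points supplied for different values of $t$ might lie on different Tits geodesics.
In dimension two we can line them up.

\begin{corollary}\label{paths}
Assume in addition that $\dim X \le 2$.
Then any two points of $\Lambda$ are joined by a $1$-Lipschitz path $[0,\pi] \to (\Lambda,\angle)$.
\end{corollary}

\begin{proof}
The identity map from $(\bd X,\angle)$ to the cone topology is uniformly continuous.
So every sequence of $1$-Lipschitz paths subconverges in the cone topology, and the limit is $1$-Lipschitz by lower semicontinuity.
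Since antipodal pairs are dense in $\Lambda \times \Lambda$, it suffices to treat an antipodal pair $\xi,\eta$.

Let $\epsilon > 0$ be small.
Theorem~\ref{intermediate} gives $\xi_\epsilon \in \Lambda$ with $\angle(\xi,\xi_\epsilon) = \epsilon$ and $\angle(\xi_\epsilon,\eta) = \pi - \epsilon$.
Let $c_\epsilon \colon [0,\pi] \to \bd X$ run at unit speed along the geodesic from $\xi_\epsilon$ to $\eta$, and then stay at $\eta$.
For $t \in (0,\pi)$, apply the theorem again to get $\zeta \in \Lambda$ with $\angle(\xi_\epsilon,\zeta) \le t$ and $\angle(\zeta,\eta) \le \pi - t$.
The triangle with vertices $\xi_\epsilon,\zeta,\eta$ has perimeter at most $2\pi - \epsilon$, so it is a tripod.
Let $c_\epsilon(s)$ be its center, with $s \le \pi - \epsilon$, and let $h$ be the length of the leg ending at $\zeta$.
Then
\[
s + h \le t \quad \text{and} \quad (\pi - \epsilon - s) + h \le \pi - t.
\]
Hence $\angle(c_\epsilon(t),\zeta) \le (t - s) + h \le \epsilon$.
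Any limit of the paths $c_\epsilon$ as $\epsilon \to 0$ therefore lies in $\Lambda$, and it joins $\xi$ to $\eta$.
\end{proof}

\section{The Geodesically Complete Core}

Throughout this section, $\dim X \le 2$, and $\Gamma$ is a countable nonelementary group containing no undistorted free group of rank two.

For $x \in X$ put $L_x = \log_x(\Lambda) \subseteq \Sigma_x$.
By Corollary~\ref{paths}, any two points of $L_x$ are joined in $L_x$ by a path of length at most $\pi$.
By Lemma~\ref{one-dimensional}(iii), $(L_x,\angle_x)$ is therefore a compact geodesic space.
If it contains no circle, it is an $\R$-tree of diameter at most $\pi$.
Define the $\Gamma$-invariant set
\[
Y = \{x \in X : L_x \text{ contains a circle}\}.
\]
Lemma~\ref{one-dimensional}(iv) gives the following extension property.
\begin{equation}\label{extension}
\text{If } x \in Y, \text{ then every direction in } \Sigma_x \text{ has an antipode in } L_x.
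\end{equation}

\begin{lemma}\label{nonempty}
The set $Y$ is not empty.
\end{lemma}

\begin{proof}
Consider the convex $1$-Lipschitz function $f = \int b_\xi \, d\nu(\xi)$ on $X$.
Let $x \notin Y$.
The tree $L_x$ has a center $\log_x \zeta$, with $\zeta \in \Lambda$, which is within $\pi/2$ of all its points.
The continuous function $\cos\angle_x(\zeta,\cdot)$ is nonnegative on $\Lambda$ and equals $1$ at $\zeta$.
By \eqref{slopes}, $f$ has negative initial slope along $[x,\zeta)$.
So every minimum point of $f$ lies in $Y$.

Suppose $f$ has no minimum.
Since $X$ is proper, $f$ is then bounded above on some ray $[o,\zeta)$, so $\Phi(\zeta) \le 0$.
For antipodal $\xi,\xi'$ we have $\cos\angle(\zeta,\xi) + \cos\angle(\zeta,\xi') \le 0$.
The integral of this expression with respect to $\nu \times \nu$ is $-2\Phi(\zeta) \ge 0$.
By Lemma~\ref{walk}(i) it vanishes almost everywhere, so $\angle(\zeta,\xi) = \pi/2$ for almost every $\xi$.
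By lower semicontinuity, all of $\Lambda$ lies within $\pi/2$ of $\zeta$.

At most one point $\zeta$ has this property.
Indeed, fix antipodal points $\xi,\xi' \in \Lambda$ and a path $c$ between them as in Corollary~\ref{paths}.
Both $c$ and $[\xi,\zeta] \cup [\zeta,\xi']$ are geodesics of length $\pi$ in the open ball of radius $\pi$ about $\zeta$.
They coincide by Lemma~\ref{one-dimensional}(i), so $\zeta = c(\pi/2)$.
Thus $\Gamma$ fixes $\zeta$, contrary to our assumption.
\end{proof}

\begin{lemma}\label{tilting}
Let $x \in X$ and $\xi,\xi' \in \Lambda$ with $\angle_x(\xi,\xi') = \pi$.
Let $c$ be a path from $\xi$ to $\xi'$ as in Corollary~\ref{paths}, let $t \in (0,\pi)$, and let $y \ne x$ lie on $[x,c(t))$.
Then $\angle_y(\xi,\xi') = \pi$.
If $x \in Y$, then also $y \in Y$.
\end{lemma}

\begin{proof}
Write $\eta = c(t)$.
The triangle inequality in $\Sigma_x$ forces
\[
\angle_x(\xi,\eta) = \angle(\xi,\eta) = t, \qquad \angle_x(\xi',\eta) = \angle(\xi',\eta) = \pi - t.
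\]
By \eqref{slopes}, $b_\xi$ and $b_{\xi'}$ are affine on $[x,\eta)$, with slopes $-\cos t$ and $\cos t$.
Their sum is thus constant on this ray.
It attains its minimum at $x$, because $x$ lies on a geodesic from $\xi'$ to $\xi$.
So $y$ is also a minimum point, and the initial slope along $[y,\xi)$ shows that $\angle_y(\xi,\xi') = \pi$.

Now assume $x \in Y$.
Let $e$ and $e'$ be the directions at $y$ toward $\eta$ and toward $x$; they are antipodal.
By \eqref{extension}, the ray $[x,\eta)$ extends backward to a geodesic whose other endpoint lies in $\Lambda$.
Hence both $e$ and $e'$ belong to $L_y$.
The slopes found above show that $\log_y \xi$ is at distances $t$ and $\pi - t$ from $e$ and $e'$, and that $\log_y \xi'$ is at distances $\pi - t$ and $t$.
If $L_y$ were a tree, both directions would lie on the segment $[e,e']$.
We would get $\angle_y(\xi,\xi') = |\pi - 2t| < \pi$, which is false.
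\end{proof}

\begin{theorem}\label{core}
The closure $Z$ of $Y$ is a $\Gamma$-invariant, convex, geodesically complete subset of $X$ with $\bd Z = \Lambda$.
The action of $\Gamma$ on $Z$ satisfies the duality condition, and every geodesic of $Z$ lies in a flat plane of $Z$.
\end{theorem}

\begin{proof}
For $x \in Y$, let $C_x$ be the union of the rays $[x,\xi)$ with $\xi \in \Lambda$.
This is a closed set.
Given $\xi \in \Lambda$, use \eqref{extension} to choose $\xi' \in \Lambda$ with $\angle_x(\xi,\xi') = \pi$.
Letting $t \to 0$ in Lemma~\ref{tilting}, we get $[x,\xi) \subseteq Z$.
So $C_x \subseteq Z$.
Conversely, if $y \in Y \smallsetminus \{x\}$, then \eqref{extension} at $y$ extends $[x,y]$ to a ray ending in $\Lambda$.
So $Y \subseteq C_x$, and we conclude that
\[
Z = C_x \qquad \text{for every } x \in Y.
\]

Thus $Z$ is star-shaped about each point of a dense subset.
It is therefore convex, and $\bd Z = \Lambda$.
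Let $p,q \in Z$ be distinct, and choose $x_n \in Y$ with $x_n \to p$.
There are rays in $Z$ from $x_n$ through $q$, and a limit of these is a ray from $p$ through $q$.
There is likewise a ray from $q$ through $p$.
So $Z$ is geodesically complete.

The duality condition holds by Lemma~\ref{walk}(iii).
By the first assertion of Lemma~\ref{tilting}, no geodesic of $Z$ is its own parallel set.
Hence the integer $k$ of Theorem~\ref{intrinsic rank} equals two.
A dense set of geodesics therefore lie in flat planes, and by properness they all do.
\end{proof}

\section{Intersections of Planes}

No group appears in this section.
We let $Z$ be a proper, geodesically complete $\CAT(0)$ space of dimension two in which every geodesic lies in a flat plane.
We call flat planes simply \emph{planes}.
If $F$ and $G$ are planes, then $F \cap G$ is a closed convex subset of each, and its interior and boundary are taken in either plane.
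For $z \in F$, the directions tangent to $F$ form a circle $\Sigma_z F \subseteq \Sigma_z$ of length $2\pi$.

\subsection{Walls}

\begin{lemma}\label{unit slope}
Let $F$ and $G$ be planes, and let $f$ be the restriction of $d(\cdot,F)$ to $G$.
If $p \in G$ is not in the interior of $F \cap G$, there is a ray $\rho$ in $G$ starting at $p$ with $f(\rho(t)) = f(p) + t$ for all $t \ge 0$.
In particular, if $f < r$ on the closed disc of radius $r$ about a point $p \in G$, then $p \in F$.
\end{lemma}

\begin{proof}
Suppose $p \notin F$, and let $q$ be the point of $F$ nearest to $p$.
By Lemma~\ref{one-dimensional}(iv), the direction from $p$ to $q$ has an antipode in $\Sigma_p G$.
So $[q,p]$ extends to a geodesic ray by a ray $\rho$ in $G$.
The extended ray makes angles at least $\pi/2$ with $F$ at $q$, so all of its points project to $q$.
This proves the claim for $p \notin F$.
The case of a boundary point of $F \cap G$ follows by taking limits.
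\end{proof}

A line in a plane $F$ is a \emph{wall} of $F$ if, for some plane $G$, it contains a nondegenerate segment in the boundary of $F \cap G$.
Convexity gives the following observation.
\begin{equation}\label{interior}
\parbox{0.82\textwidth}{If $F \cap G$ contains a ray that is not parallel to a wall of $F$, then this ray, apart from its origin, lies in the interior of $F \cap G$.}
\end{equation}

\begin{lemma}\label{countable walls}
Every plane has at most countably many walls.
\end{lemma}

\begin{proof}
Let $\ell$ be a wall of $F$, and let $I \subseteq \ell$ be a segment in the boundary of $F \cap G$.
Apply Lemma~\ref{unit slope} at the midpoint of $I$.
Since $f \le d(\cdot,I)$, the ray $\rho$ is perpendicular to $I$.
For $q$ in the half-strip of $G$ over $I$ that contains $\rho$, we have
\[
f(q) \ge \lim_{t \to \infty} \bigl(t - d(q,\rho(t))\bigr) = d(q,I).
\]
So on this half-strip the nearest point projection $\pi_F$ is the orthogonal projection to $I$.
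Choose a closed disc $D_\ell$ of rational radius in the half-strip.
Then $\pi_F$ maps every subdisc of $D_\ell$ onto a nondegenerate segment of $\ell$.

Suppose $F$ has uncountably many walls.
The space of continuous maps from a disc to $Z$ is separable.
So for some $\ell \ne \ell'$, the discs $D_\ell$ and $D_{\ell'}$ have the same radius $r$ and have isometric parametrizations at uniform distance less than $r/4$.
By Lemma~\ref{unit slope}, the concentric subdisc of $D_\ell$ of radius $r/2$ lies in the plane chosen for $\ell'$.
It is within $3r/4$ of the center of $D_{\ell'}$, so it lies in $D_{\ell'}$.
Then $\ell$ and $\ell'$ share a segment, a contradiction.
\end{proof}

\subsection{Corners}

We use two classical results.
First, let a finite connected metric graph have all valences at least three, no circle shorter than $2\pi$, and diameter at most $\pi$.
Then all its edges have the same length $\pi/m$ for an integer $m \ge 1$, and if $m \ge 2$ the graph is a thick generalized $m$-gon (Ballmann and Brin \cite[\S 6]{bb}).
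Second, a finite thick generalized $m$-gon has $m \in \{2,3,4,6,8\}$ (Feit and Higman \cite{fh}).

\begin{lemma}\label{links}
For every $z \in Z$, the space $\Sigma_z$ is a finite graph.
The length of every arc joining two of its branch points is a multiple of $\pi/24$.
\end{lemma}

\begin{proof}
By geodesic completeness $\Sigma_z = \log_z(\bd Z)$, so $\Sigma_z$ is compact.
Every direction, and every antipodal pair of directions, is tangent to a geodesic and hence lies on some circle $\Sigma_z F$.
Thus $\Sigma_z$ is a geodesic space of diameter $\pi$.
Its balls of radius $1$ are trees, by Lemma~\ref{one-dimensional}, and these trees have no endpoints in their interiors.
So distinct points at distance $1/2$ from the center of such a ball can be pushed outward to points at mutual distance at least $1$.
By compactness there are only finitely many of them.
It follows that $\Sigma_z$ is a finite graph without vertices of valence one.
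If it is not a circle, take its branch points as vertices and apply the two results above.
\end{proof}

In the next two lemmas, $F$ and $G$ are planes and $C = F \cap G$ has nonempty interior.
We identify both planes with $\R^2$ by isometries that agree on $C$.
A boundary point of $C$ is \emph{smooth} if $C$ has exactly one outer unit normal there, and is a \emph{corner} otherwise.

\begin{lemma}\label{corners}
The angle of $C$ at every corner is a multiple of $\pi/24$.
\end{lemma}

\begin{proof}
At a corner $z$, the tangent cone of $C$ defines a closed arc $J \subseteq \Sigma_z F \cap \Sigma_z G$.
By Lemma~\ref{links}, it suffices to show that both endpoints of $J$ are branch points.
Otherwise the two circles share an open arc $J'$ disjoint from $J$.
The $1$-Lipschitz function $f = d(\cdot,F)$ on $G$ has derivative zero at $z$ in every direction of $J'$.
Fix $v \in J'$.
There is $\delta > 0$ such that, for all small $r$, we have $f < \delta r$ on the disc of radius $\delta r$ about $z + rv \in G$.
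Lemma~\ref{unit slope} gives $z + rv \in C$.
So $v \in J$, a contradiction.
\end{proof}

\subsection{Smooth points}

\begin{lemma}\label{smooth}
Only countably many vectors occur as outer unit normals at smooth boundary points of $C$.
\end{lemma}

\begin{proof}
Let $z$ be a smooth boundary point with normal $n$.
Define $\gamma(t)$ to be the point $z + tn$ of $F$ for $t \ge 0$, and the point $z + |t|n$ of $G$ for $t \le 0$.
We first check that $\gamma$ is a geodesic.
Let $n_F,n_G \in \Sigma_z$ be the directions of its two halves.
The ray given by Lemma~\ref{unit slope} at $z$ is an outer normal to $C$, so it has direction $n_G$.
Hence $n_G$ is at distance at least $\pi/2$ from $\Sigma_z F$.
Let $w \in \Sigma_z F \cap \Sigma_z G$ be tangent to the boundary of $C$; it is at distance $\pi/2$ from both $n_F$ and $n_G$.
If $\angle_z(n_F,n_G) < \pi$, then the triangle with vertices $w,n_F,n_G$ is a tripod whose center is not $w$.
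This center lies on $[w,n_F] \subseteq \Sigma_z F$, at distance less than $\pi/2$ from $n_G$, which is impossible.
So $\gamma$ is a geodesic.

Suppose there are uncountably many such normals.
By Lemma~\ref{countable walls}, uncountably many remain after we discard those parallel to a wall of $F$ or of $G$.
Choose a smooth boundary point for each remaining normal.
Among the resulting pairs, some $(z,n)$ is a limit of pairs $(z',n')$ with $n' \ne n$.
Let $\gamma$ and $\gamma'$ be the corresponding geodesics, and let $H$ be a plane containing $\gamma$.
By \eqref{interior}, $H$ contains a neighborhood of $\gamma(1)$ in $F$ and a neighborhood of $\gamma(-1)$ in $G$.
So if $(z',n')$ is close to $(z,n)$, then $H$ contains $\gamma'([-1,1])$.
It follows that
\[
d(\gamma(t),\gamma'(t))^2 = \bigl| z' - z + |t|(n' - n) \bigr|^2
\]
is a polynomial in $t$ on $[-1,1]$.
Therefore $\langle z' - z, n' - n \rangle = 0$.
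By convexity of $C$ we have $\langle z' - z, n \rangle \le 0 \le \langle z' - z, n' \rangle$, so both terms vanish.
But then $n'$ is a second outer normal at $z$, a contradiction.
\end{proof}

\subsection{Planes do not look small}

\begin{lemma}\label{sector}
Let $F$ and $G$ be planes.
If $C = F \cap G$ contains a ray that is not parallel to a wall of $F$, then $C$ contains a sector of angle $\pi/24$.
\end{lemma}

\begin{proof}
By \eqref{interior}, $C$ has nonempty interior.
It is not a strip, since the ray would then be parallel to a wall.
The claim is clear if $C$ is a plane or a half-plane, so assume $C$ contains no line.
Let $\alpha \in [0,\pi)$ be the angle of the recession cone of $C$.
The set $N$ of outer unit normals of $C$ lies in the polar cone and contains all unit vectors of its interior.
So $N$ is an interval of length $\pi - \alpha$.

The normals at a corner form a closed interval whose length is a positive multiple of $\pi/24$, by Lemma~\ref{corners}.
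These intervals have disjoint interiors, so there are finitely many.
Their complement in $N$ is relatively open, and is countable by Lemma~\ref{smooth}; hence it is empty.
Thus $N$ is closed and $\alpha$ is a multiple of $\pi/24$.

If $\alpha = 0$, then $N$ is a closed half-circle.
So $C$ has a supporting line parallel to the given ray, and this line meets $C$ in a ray.
It is then a wall of $F$, contrary to the hypothesis.
\end{proof}

\begin{proposition}\label{visual size}
For every plane $F \subseteq Z$ and every $x \in Z$, there are $\zeta,\zeta' \in \bd F$ with $\angle_x(\zeta,\zeta') \ge \pi/24$.
\end{proposition}

\begin{proof}
We may assume $x \notin F$.
For each $y \in F$, Lemma~\ref{one-dimensional}(iv) extends $[x,y]$ to a ray that stays in $F$ after $y$.
These rays from $x$ cover $F$, so there are uncountably many of them, and distinct ones have distinct endpoints in $\bd F$.
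By Lemma~\ref{countable walls}, one of them meets $F$ in a ray that is not parallel to a wall.
Extend it to a geodesic, and let $G$ be a plane containing that geodesic.
By Lemma~\ref{sector}, $\bd F \cap \bd G$ contains an arc of length $\pi/24$.
Since $x \in G$, its endpoints make an angle $\pi/24$ at $x$.
\end{proof}

\section{Free Subgroups}

\begin{proof}[Proof of the Main Theorem]
Suppose $\Gamma$ is nonelementary and contains no undistorted free group of rank two.
The group $\Isom(X)$ is second countable, and stabilizers of boundary points and of flats are closed in it.
So we may replace $\Gamma$ by a countable dense subgroup.
Let $Z$ be the core given by Theorem~\ref{core}.

First, $\Gamma$ acts minimally on $\Lambda = \bd Z$.
Indeed, let $\zeta,\xi \in \Lambda$.
Since $Z$ is geodesically complete, $\zeta$ has an antipode $\eta \in \Lambda$.
Choose $g_n \in \Gamma$ with $g_n o \to \xi$ and $g_n^{-1}o \to \eta$.
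Then $g_n\zeta \to \xi$ by Lemma~\ref{convergence}.

The set where $\Phi|_\Lambda$ attains its minimum is nonempty and closed.
It is $\Gamma$-invariant, because $\Phi(\zeta) = \sum_g \mu(g)\Phi(g^{-1}\zeta)$.
So $\Phi$ is constant on $\Lambda$, and the constant is $1$ by Lemma~\ref{walk}(i).
In other words, \emph{every} point of $\Lambda$ is antipodal to $\nu$-almost every point.

Now let $F$ be a plane in $Z$.
Almost every $\eta \in \Lambda$ is antipodal to all points of a countable dense subset of the circle $\bd F$, and hence to all of $\bd F$.
Fix such an $\eta$, any $\xi \in \Lambda$, and $g_n \in \Gamma$ with $g_n o \to \xi$ and $g_n^{-1}o \to \eta$.
By Lemma~\ref{convergence}, the circles $g_n \bd F$ converge uniformly to $\xi$.
So for fixed $x \in Z$, the diameter of $\log_x(\bd(g_n F))$ tends to zero.
This contradicts Proposition~\ref{visual size}.
\end{proof}

\section{Application: fundamental groups}\label{sec:application}

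To pass from the Main Theorem to the Main Corollary, we must understand groups that fix a point at infinity.

\begin{lemma}\label{horospherical}
Let $X$ be a proper $\CAT(0)$ space of dimension at most two, and let $\xi \in \bd X$.
If a finitely generated group $K$ acts freely and properly discontinuously by isometries on $X$ and preserves $b_\xi$, then $K$ is free.
\end{lemma}

\begin{proof}
Let $\phi_s(x)$ be the point at distance $s$ from $x$ on $[x,\xi)$.
We first show that horospheres have dimension at most one.
Let $C$ be a compact subset of a horosphere.
The map $C \times [0,1] \to X$ given by $(x,s) \mapsto \phi_{\epsilon s}(x)$ has fibers of diameter at most $2\epsilon$.
Since $\epsilon > 0$ is arbitrary, $\dim C + 1 = \dim(C \times [0,1]) \le 2$.

Put $N_t = K \backslash \{b_\xi \ge -t\}$ for $t \in \mathbb{N}$, with base point the image of $o$.
Using $\phi$, this space deformation retracts to the quotient of a horosphere, a separable metric space of dimension at most one.
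Finitely generated subgroups of the fundamental group of such a space are free, by Curtis and Fort \cite{cf}.

Every compact subset of $K \backslash X$ lies in some $N_t$, so $K = \varinjlim \pi_1(N_t)$.
Choose finitely many loops generating $K$.
For large $t$ they generate a free subgroup $K_t$ of $\pi_1(N_t)$.
The maps $K_t \to K_{t+1}$ are onto, and $K = \varinjlim K_t$.
The ranks of the $K_t$ are eventually constant, and free groups of finite rank are Hopfian.
So these maps are eventually isomorphisms, and $K$ is free.
\end{proof}

\begin{proof}[Proof of the Main Corollary]
The universal cover $X$ of $N$ is a proper $\CAT(0)$ space of dimension at most two.
Let $\Gamma \le \pi_1(N)$ contain no nonabelian free group.
By the Main Theorem, $\Gamma$ is elementary.

If $\Gamma$ preserves a flat, it acts freely and properly discontinuously on $\R^k$ with $k \le 2$.
So it is trivial, $\mathbb{Z}$, $\mathbb{Z}^2$, or the Klein bottle group.
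If $\Gamma$ fixes $\xi \in \bd X$, then $g \mapsto b_\xi(go)$ is a homomorphism $\Gamma \to \R$.
By Lemma~\ref{horospherical}, the finitely generated subgroups of its kernel are free, and hence cyclic.
So the kernel is abelian.
In both cases $\Gamma$ is metabelian.
\end{proof}

\end{document}
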